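\documentclass{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lap}{\Delta}
\newcommand{\grad}{\nabla}
\newcommand{\bd}{\partial}
\newcommand{\vol}{\operatorname{Vol}}
\newcommand{\inter}{\operatorname{int}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}

\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}

\title{Three-Manifolds with Non-Negative Scalar Curvature at Infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which orientable three-manifolds carry a complete metric whose scalar curvature $R$ is non-negative outside a compact set. The answer is unchanged if one only asks that $-\gamma\lap+R$ have finite index for some $0<\gamma<6$, and the constant $6$ is sharp.
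\end{abstract}

\maketitle

\section{Introduction}

On a surface, the sign of the curvature near infinity controls the topology near infinity. By work of Cohn-Vossen and Huber \cite{huber}, a complete surface whose curvature is non-negative outside a compact set is a closed surface with finitely many punctures. Fischer-Colbrie \cite{fc} reached the same conclusion for minimal surfaces of finite index in three-manifolds of non-negative scalar curvature. In intrinsic terms, it is enough that $-\gamma\lap+R$ have finite index for some $0<\gamma<8$; see \cite{castillon,espinar}.

In dimension three, Yau \cite[Problem 27]{yau} asked for a classification of the manifolds with complete metrics of positive scalar curvature. After the work of Schoen-Yau \cite{sy79,sy82}, Gromov-Lawson \cite{gl83}, Perelman \cite{perelman} and many others, this classification was recently completed in \cite{classification}. It assumes the sign condition at every point. The counterpart of Huber's theorem is the following problem about ends.

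\begin{problem}
\label{main-problem}
Which three-manifolds carry a complete metric with non-negative scalar curvature outside a compact set? Can such a manifold be irreducible and of infinite topological type?
\end{problem}

We solve this problem for orientable manifolds. Call a three-manifold \emph{toral} if it is the interior of a compact, connected, orientable manifold whose boundary is a possibly empty union of tori. Say that $M$ is a \emph{locally finite connected sum} of manifolds $P_\alpha$ if cutting $M$ along a locally finite family of disjoint spheres, and capping with balls, produces the disjoint union of the $P_\alpha$. The spheres need not separate, so $S^2\times S^1$ does not have to be listed as a summand.

\begin{theorem}
\label{theorem-main}
Let $M$ be a connected, orientable three-manifold without boundary, and let $0\le\gamma<6$. The following are equivalent.
\begin{itemize}
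\item[(i)] $M$ has a complete metric with $R>0$ outside a compact set.
\item[(ii)] $M$ has a complete metric for which there is a compact set $K$ with
\begin{equation}
\label{spectral}
\int_M \gamma\vert\grad f\vert^2+Rf^2\,dv\ge0\quad\text{for all } f\in C_c^\infty(M-K).
\end{equation}
\item[(iii)] $M$ is a locally finite connected sum of toral manifolds, all but finitely many of which are spherical space forms or copies of $\R^2\times S^1$.
\end{itemize}
\end{theorem}

For $\gamma=0$, condition (ii) is the hypothesis of Problem \ref{main-problem}. For $\gamma>0$ it holds whenever $-\gamma\lap+R$ has finite index, since its failure gives infinitely many negative directions with disjoint supports.

\begin{rem}
The theorem fails for $\gamma=6$. Let $\Sigma$ be a closed orientable hyperbolic surface and give $\Sigma\times\R$ the metric $dt^2+\cosh^2(t)\,g_\Sigma$. Then $R=-6$, and $u=1/\cosh t$ solves $\lap u=-u$. Hence \eqref{spectral} holds with $\gamma=6$ and $K$ empty. But $\Sigma\times\R$ violates the conclusion of the next corollary.
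\end{rem}

\begin{corollary}
\label{cor-irreducible}
An irreducible, connected, orientable three-manifold which satisfies \emph{(ii)} is either toral or diffeomorphic to $\R^3$.
\end{corollary}

This excludes every contractible manifold other than $\R^3$. It also excludes every irreducible manifold with infinitely generated fundamental group, such as an increasing union of solid tori in which each is a non-trivial cable in the next. Taking $\gamma=2$ gives a version of Fischer-Colbrie's theorem in one dimension higher.

\begin{corollary}
\label{cor-index}
Let $M^3$ be a complete, connected, orientable, two-sided, immersed minimal hypersurface of finite index in a four-manifold with non-negative scalar curvature. Then $M$ satisfies \emph{(iii)}.
\end{corollary}

The main new ingredient is a finiteness theorem for closed manifolds. For a closed orientable three-manifold $Z$, let $a(Z)$ be the number of its aspherical prime summands. Let $\tau(Z)$ be the largest number of disjoint, pairwise non-parallel, incompressible tori in the disjoint union of these summands. Given positive constants $\Lambda=(\Lambda_0,\Lambda_1,\dots)$, we say that a metric is \emph{$\Lambda$-bounded} on a set if $\operatorname{inj}\ge1/\Lambda_0$ and $\vert\grad^k\operatorname{Rm}\vert\le\Lambda_k$ for all $k\ge 0$ at each point of the set.

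\begin{theorem}
\label{theorem-count}
Let $Z$ be a closed, connected, orientable Riemannian three-manifold, and let $U_1$ be the unit neighborhood of $U=\{R\le0\}$. If the metric is $\Lambda$-bounded on $U_1$, then
\[
a(Z)+\tau(Z)\le C(\Lambda)\vol(U_1).
\]
\end{theorem}

\begin{rem}
No bound is imposed on the geometry outside $U_1$. When $U$ is empty, this is the classical obstruction to positive scalar curvature. The hyperbolic pieces of $Z$ are controlled by Perelman's volume estimate. The difficulty lies in the Seifert pieces, which that estimate does not detect.
\end{rem}

\subsection{Discussion}
Manifolds with uniformly positive scalar curvature were classified by Bessi\`eres-Besson-Maillot \cite{bbm} under bounded geometry, and by Wang \cite{wang-uniform} in general. Without uniformity, Wang \cite{wang-contractible} ruled out the Whitehead manifold. Chodosh-Lai-Xu \cite{clx} showed that, for $R\ge0$ and bounded geometry, a contractible manifold is $\R^3$ and an open handlebody has genus at most one. Their strategy is to find an exhaustion by domains bounded by spheres and tori, and we follow it as well. Yan-Zhu \cite{yanzhu} weakened the bounded geometry assumption using harmonic functions, and You-Zhang \cite{youzhang} removed it. The classification in \cite{classification}, which also covers non-orientable manifolds, is the closest earlier result. We do not use these theorems. If $R>0$ everywhere, our argument produces only spherical summands and copies of $\R^2\times S^1$, and we claim no novelty for that case.

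Lott \cite{lott} gave an obstruction to non-negative scalar curvature outside a compact set under an additional hypothesis. To our knowledge, Problem \ref{main-problem} has remained open. Two basic tools of the global theory are lost here: the fundamental group may contain surface groups, and a stable minimal plane no longer has a universal bound on its total scalar curvature. Theorem \ref{theorem-count} takes their place.

Our analysis at infinity uses the level sets of a potential, as does work of Mazurowski and Yao \cite{my-quantification,my-rigidity}. They study a Green's function for a metric whose derivatives are uncontrolled at infinity. Quantities attached to a single level set are then unstable, so they average over a range of levels. The average is a bulk integral which is continuous in a Sobolev norm, and which they show tends to zero at infinity. We take a similar average of a different quantity, a weighted area of the level sets of a nonlinear potential. Sobolev continuity then lets us work even though those level sets may be non-compact.

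We also use Gromov's $\mu$-bubbles \cite{gromov}. Positivity of the conformal Robin form on a region cut out by $\mu$-bubbles appears, under a quadratic decay hypothesis, in work of Wang-Zhu \cite{wangzhu}. The proof of Theorem \ref{theorem-count} is modeled on the Kneser-Haken principle that most regions between many disjoint surfaces are thin. For related uses of stable minimal surfaces, see \cite{ast,hass,lm}. Compressing an exhaustion in the complement of a compact set is the end reduction technique of \cite{bt}.

\subsection{Sketch of Proof}
The substantial implication is (ii)$\Rightarrow$(iii). After a conformal change, the scalar curvature is positive outside a compact set.

First we solve $\lap\psi=\psi^5$ outside a large compact set, so that $\psi^4g$ has scalar curvature at least $-8$. The averaged area of the level sets of $\psi$ in this metric is bounded by the tail of a finite energy. Hence there are enclosing surfaces of arbitrarily small area. A $\mu$-bubble of small area has non-negative Euler characteristic, so $M$ is exhausted by domains bounded by spheres and tori.

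Next we embed arbitrarily large parts of $M$ in closed manifolds whose scalar curvature is positive outside a region of fixed geometry. To prove Theorem \ref{theorem-count}, we cut such a manifold along stable minimal spheres and tori. All but a bounded number of the pieces meet $U$ in thin slabs. An area minimizing surface in one of these pieces crosses $U$ only in narrow strips. Cutting the strips and applying the Gauss-Bonnet theorem shows that the surface is a sphere, a disk, or an annulus. This cannot be so in all finite covers of a Seifert piece with hyperbolic base.

It follows that the tori of the exhaustion which are incompressible outside a given compact set fall into finitely many homotopy classes. A topological argument turns this into the decomposition in (iii).

\subsection{Organization}
Section \ref{section-potential} constructs the exhaustion and the closed manifolds. Section \ref{section-count} proves Theorem \ref{theorem-count}. Section \ref{section-decomposition} proves Theorem \ref{theorem-main} and its corollaries. Appendix \ref{appendix} states the standard results that we quote.

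All manifolds and metrics are smooth, and all three-manifolds are orientable. A \emph{domain} is a compact connected submanifold of codimension zero. We write $X\vert F$ for $X$ cut along a surface $F$, and $\widehat X$ for $X$ with its boundary spheres capped by balls. Mean curvature is computed with the outward normal, so that a Euclidean ball has $H>0$.

\section{The Potential at Infinity}
\label{section-potential}

In this section $M$ is connected and non-compact, and $g_0$ is a complete metric satisfying \eqref{spectral} with a constant $\gamma_0<6$.

\subsection{A Conformal Change}
We begin by trading completeness for a pointwise inequality.

\begin{prop}
\label{normalize}
There are a metric $g$, a smooth function $\omega>0$, a constant $c>\frac23$, and a domain $K_0$ such that $\omega^2g=g_0$ and
\begin{equation}
\label{pointwise}
R_g>c\,\vert\grad\log\omega\vert_g^2\quad\text{on } M-\inter K_0.
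\end{equation}
\end{prop}

\begin{proof}
We compute with $g_0$. We may assume that $K$ is a domain and that every component of $M-K$ is unbounded. Fix $\gamma\in(\gamma_0,6)$. For each compact $L$, the Poincar\'e inequality gives $\int_Lf^2\le C_L\int_M\vert\grad f\vert^2$ for all $f$ vanishing on $K$. Summing over a partition of unity with small weights, we obtain a smooth function $W>0$ with
\[
\int Wf^2\le(\gamma-\gamma_0)\int\vert\grad f\vert^2\quad\text{for all } f\in C^\infty_c(M-K).
\]
So $-\gamma\lap+R-W$ is non-negative on $M-K$, and it has a positive solution $u$ there \cite{fcs}. Alter $u$ near $K$ so that it extends to a smooth positive function on $M$. Put $\phi=u^{\gamma/8}$, $g=\phi^4g_0$, and $\omega=\phi^{-2}$. Outside a compact set,
\[
R_g=\phi^{-4}\left(R-8\frac{\lap\phi}{\phi}\right)=\phi^{-4}W+\frac{2(8-\gamma)}{\gamma}\vert\grad\log\omega\vert_g^2.
\]
The coefficient $c=2(8-\gamma)/\gamma$ exceeds $\frac23$ because $\gamma<6$.
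\end{proof}

From now on in this section, geometric quantities refer to $g$ unless we say otherwise.

\subsection{Barriers}
The next lemma makes up for the possible incompleteness of $g$.

\begin{lemma}
\label{barrier}
Let $g$ be any metric on $M$ such that $\omega^2g$ is complete, let $c>\frac23$, and let $V>0$ be continuous. Every domain $L$ lies in the interior of a domain $D$ with a smooth function $h\colon\inter D\to[0,\infty)$ such that $h=0$ on $L$, $h\to\infty$ at $\bd D$, and
\[
2\vert\grad h\vert\le\tfrac32h^2+c\,\vert\grad\log\omega\vert^2+V.
\]
\end{lemma}

\begin{proof}
Choose a smooth proper function $r\colon M\to[0,\infty)$ with $\vert\grad r\vert\le\omega$, and a number $r_0$ with $r<r_0$ on $L$. Let $\sigma=\frac32-\frac1c>0$. Let $\zeta$ be a non-decreasing cut-off function which is $0$ on $[0,r_0]$ and $1$ on $[r_0+1,\infty)$. For a large regular value $r_1$, let $D$ be the component of $\{r\le r_1\}$ containing $L$, and set
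\[
h=\omega k(r),\qquad k(r)=\frac{2\zeta(r)}{\sigma(r_1-r)}.
\]
Then
\[
2\vert\grad h\vert\le2h\vert\grad\log\omega\vert+2\omega^2k'\le\tfrac1ch^2+c\,\vert\grad\log\omega\vert^2+2\omega^2k'.
\]
Where $r\ge r_0+1$, we have $2\omega^2k'=\sigma h^2$. On the compact set $\{r\le r_0+1\}$, we have $2\omega^2k'\le V$ once $r_1$ is large.
\end{proof}

We recall the basic facts about $\mu$-bubbles \cite{chodoshli,gromov}. Let $L\subset\inter D$ be domains, and let $h$ be smooth on $\inter D$ with $h\to+\infty$ at $\bd D$. Consider
\[
\mathcal A(\Omega)=\vert\bd\Omega\vert+\int_\Omega h\,dv
\]
on sets of finite perimeter with $L\subset\Omega\subset\subset\inter D$. The surfaces parallel and close to $\bd D$ satisfy $H+h>0$. By the divergence theorem they are barriers, so a minimizer $\Omega$ exists. In the same way, if $H_{\bd L}+h<0$ along $\bd L$, then $\Omega$ contains a neighborhood of $L$. Away from $L$, the boundary $\bd\Omega$ is smooth with $H=-h$. For a closed component $\Sigma$ of $\bd\Omega$ disjoint from $L$, the second variation formula and the Gauss equation give
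\begin{equation}
\label{bubble-stability}
\int_\Sigma R+\tfrac32h^2-2\vert\grad h\vert\,da\le4\pi\chi(\Sigma).
\end{equation}

\subsection{Averaging over Level Sets}
Fix a domain $K\supset K_0$ and let $E=M-\inter K$. Complete $C_c^\infty(E)$ in the norm $\|\grad f\|_{L^2}+\|f\|_{L^6}$, without imposing any condition on $\bd K$. Let $\mathcal H$ be the closure in this space of the functions in $C_c^\infty(E)$ which equal $1$ on $\bd K$. The strictly convex, coercive functional
\[
f\mapsto\int_E\vert\grad f\vert^2+\tfrac13f^6\,dv
\]
has a unique minimizer $\psi\in\mathcal H$. Truncation shows that $0\le\psi\le1$. Thus $\psi$ is smooth up to $\bd K$ and solves
\[
\lap\psi=\psi^5.
\]
Every component of $E$ meets $\bd K$, so $\psi>0$ by the strong maximum principle.

We do not know that $\psi$ tends to zero at infinity, so its level sets may be non-compact. We therefore pass to an average; compare \cite{my-rigidity}. Fix a smooth function $\theta\ge0$ supported in $(\frac12,1)$ with $\int\theta=1$. For $0<\delta<1$ and $f\in\mathcal H$, define
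\[
\mathcal D_\delta(f)=\frac1\delta\int_E\theta(f/\delta)\,\psi^4\,\vert\grad f\vert\,dv.
\]
When $f$ is smooth, the co-area formula shows that $\mathcal D_\delta(f)$ is a weighted average of the areas of the level sets $\{f=t\}$, $\delta/2<t<\delta$, in the metric $\psi^4g$.

\begin{prop}
\label{average}
Each functional $\mathcal D_\delta$ is continuous on $\mathcal H$, and $\mathcal D_\delta(\psi)\to0$ as $\delta\to0$.
\end{prop}

\begin{proof}
Since $\psi^8\le\psi^6$, we have $\psi^4\in L^2$. If $f_j\to f$ in $\mathcal H$, then $\vert\grad f_j\vert\to\vert\grad f\vert$ in $L^2$. Also $\theta(f_j/\delta)\psi^4\to\theta(f/\delta)\psi^4$ in $L^2$, by dominated convergence along subsequences. This proves continuity. Next, $\psi<\delta$ wherever $\theta(\psi/\delta)\neq0$, and so
\[
\mathcal D_\delta(\psi)\le C\int_{\{\psi<\delta\}}\psi^3\vert\grad\psi\vert\,dv\le C\int_{\{\psi<\delta\}}\vert\grad\psi\vert^2+\psi^6\,dv.
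\]
The last integrand is integrable on $E$, and $\psi>0$. Hence the right hand side tends to zero.
\end{proof}

\begin{corollary}
\label{small-area}
For every $\eps>0$ there is a domain $\Omega_0$ with $K\subset\inter\Omega_0$ and $\int_{\bd\Omega_0}\psi^4\,da<\eps$.
\end{corollary}

\begin{proof}
Choose $\delta$ with $\mathcal D_\delta(\psi)<\eps$. By continuity, there is a smooth, compactly supported $f\in\mathcal H$ with $\mathcal D_\delta(f)<\eps$. Some regular value $t\in(\delta/2,\delta)$ then satisfies $\int_{\{f=t\}}\psi^4\,da<\eps$. Let $\Omega_0$ be the component of $K\cup\{f\ge t\}$ containing $K$.
\end{proof}

\subsection{Spheres and Tori}
We now use these small surfaces as competitors for a $\mu$-bubble.

\begin{prop}
\label{exhaustion}
Every compact subset of $M$ lies in the interior of a domain whose boundary consists of spheres and tori.
\end{prop}

\begin{proof}
Choose $K$ above to contain the given set, and extend $\psi$ to a smooth positive function on $M$. For $0\le\eta\le1$ let $g_\eta=(\psi+\eta)^4g$. By \eqref{pointwise}, on $E$ we have
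\begin{equation}
\label{scalar-eta}
R_{g_\eta}=\frac{R_g}{(\psi+\eta)^4}-\frac{8\psi^5}{(\psi+\eta)^5}\ge c\,\vert\grad\log\omega\vert^2_{g_\eta}-8.
\end{equation}
Fix a collar $\bd K\times[0,3]\subset E$. The metrics $g_\eta$ form a compact family on this collar. Hence there is $\eps\in(0,1)$, independent of $\eta$, with the following two properties in the metric $g_\eta$.
\begin{itemize}
\item[(a)] A properly embedded minimal surface in $\bd K\times(0,3)$ which meets $\bd K\times[1,2]$ has area at least $\eps$.
\item[(b)] A set which contains $K$ and misses a component of $\bd K\times[1,2]$ has perimeter at least $\eps$.
\end{itemize}
The first follows from the monotonicity formula, and the second from projecting onto $\bd K$.

Take $\Omega_0$ from Corollary \ref{small-area}, and then $\eta>0$ so small that $\bd\Omega_0$ has $g_\eta$-area less than $\eps$. We work with $g_\eta$ for the rest of the proof. The metric $\omega^2g_\eta$ is complete. Apply Lemma \ref{barrier} with $V=1$ to obtain a function $h$ which vanishes on $\Omega_0$ and on the collar. Let $\Omega$ minimize $\mathcal A$ among sets containing $K$. Then
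\[
\vert\bd\Omega\vert\le\mathcal A(\Omega)\le\mathcal A(\Omega_0)=\vert\bd\Omega_0\vert<\eps.
\]
By (a) and (b), $\Omega$ contains $\bd K\times[1,2]$ in its interior. So the boundary of $\Omega\cup(\bd K\times[0,2])$ consists of smooth closed components $\Sigma$ of $\bd\Omega$ lying in $\inter E$. Combining \eqref{bubble-stability}, \eqref{scalar-eta} and Lemma \ref{barrier} gives
\[
4\pi\chi(\Sigma)\ge-9\vert\Sigma\vert>-9.
\]
Since $\Sigma$ is orientable, it is a sphere or a torus. The component of $\Omega\cup(\bd K\times[0,2])$ containing $K$ is the required domain.
\end{proof}

\subsection{Closing Up}
The next proposition allows us to apply Theorem \ref{theorem-count} to $M$.

\begin{prop}
\label{closing}
There are $\Lambda$ and $A<\infty$ with the following property. Every compact subset of $M$ lies in the interior of a domain $\Omega$ whose double has a metric which is $\Lambda$-bounded on $U_1$ and satisfies $\vol(U_1)\le A$.
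\end{prop}

\begin{proof}
Fix a smooth function $q$ with $q>c\vert\grad\log\omega\vert^2$ on $M$ and $q=R$ outside $K_0$. Let $V=\frac12(q-c\vert\grad\log\omega\vert^2)$. Also fix a domain $K_1$ with $K_0\subset\inter K_1$.

{\bf Step 1.} We find a domain on which a Robin form is positive. Let $L$ be a domain containing $K_1$ and the given compact set. Lemma \ref{barrier} gives a function $h_0$ vanishing on a neighborhood of $L$. Choose a smooth $h_1\ge0$, compactly supported in that neighborhood, with $h_1>H_{\bd L}$ along $\bd L$. Minimize $\mathcal A$ for $h=h_0-h_1$ among sets containing $L$. The minimizer is smooth, and we let $\Omega$ be its component containing $L$. Its boundary satisfies $H\ge-h_0$.

Let $f\in C^\infty(\Omega)$ and $w=h_0f^2$. For almost every $t>0$, removing $\{w>t\}$ from the minimizer gives an admissible competitor. Therefore
\[
\vert\bd\Omega\cap\{w>t\}\vert+\int_{\{w>t\}}h_0\,dv\le\vert\{w=t\}\vert.
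\]
Integrating in $t$ gives $\int_{\bd\Omega}w+\int_\Omega h_0w\le\int_\Omega\vert\grad w\vert$. It follows that
\begin{align*}
-2\int_{\bd\Omega}Hf^2&\le\int_\Omega(2\vert\grad h_0\vert-2h_0^2)f^2+4h_0\vert f\vert\vert\grad f\vert\\
&\le\int_\Omega8\vert\grad f\vert^2+(2\vert\grad h_0\vert-\tfrac32h_0^2)f^2\le\int_\Omega8\vert\grad f\vert^2+(q-V)f^2.
\end{align*}

{\bf Step 2.} By Step 1, for small $\eps>0$ the problem
\[
-8\lap\phi+q\phi=\lambda\phi\ \text{ in }\Omega,\qquad4\bd_\nu\phi+H\phi=\eps\phi\ \text{ on }\bd\Omega
\]
has first eigenvalue $\lambda>0$. A fixed test function supported in $K_0$ bounds $\lambda$ from above independently of $\Omega$. Normalize the first eigenfunction $\phi>0$ to equal $1$ at a fixed point of $K_0$. The Harnack inequality and interior estimates bound $\phi$, $1/\phi$, and all derivatives of $\phi$ on compact subsets of $\inter K_1$, independently of $\Omega$.

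The metric $\phi^4g$ has scalar curvature $\lambda\phi^{-4}>0$ outside $K_0$, and its boundary has mean curvature $\eps\phi^{-2}>0$. By the doubling construction of Gromov and Lawson \cite{gl-spin}, in the local form given in \cite{bh}, we can change it in an arbitrarily small neighborhood of $\bd\Omega$ so that it doubles smoothly and still has positive scalar curvature there. On the double, $U$ lies in the two copies of $K_0$. After scaling by a constant independent of $\Omega$, the set $U_1$ lies in the two copies of a fixed compact subset of $\inter K_1$. The bounds on $\phi$ now provide $\Lambda$ and $A$.
\end{proof}

\section{Counting Tori}
\label{section-count}

In this section $Z$, $U$, $U_1$ and $\Lambda$ are as in Theorem \ref{theorem-count}.

\subsection{Definitions}
A \emph{stable family} is a finite union $F\subset Z$ of disjoint, closed, embedded minimal surfaces whose two-sided covers are stable. A \emph{piece} is a component $X$ of $Z\vert F$. It is a compact manifold with minimal boundary, and we set
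\[
v(X)=\vol(X\cap U_1).
\]
For a fixed family $F$, these numbers add up to $\vol(U_1)$.

Let $X'$ be a finite cover of a piece. By Proposition \ref{relative}, every class in $H_2(X',\bd X';\Z)$ has an area minimizing representative. We call each connected component $S$ of its support a \emph{minimizer}, and we write $S_U$ for the compact set of points of $S$ lying over $U$. Let $K_S$ be the Gauss curvature of $S$, and let $\kappa$ be the geodesic curvature of $\bd S$. Since $\bd X'$ is minimal, stability and the Gauss equation give
\begin{equation}
\label{free-stability}
\frac12\int_SRf^2\le\int_S\vert\grad f\vert^2+K_Sf^2+\int_{\bd S}\kappa f^2
\end{equation}
for every Lipschitz function $f$ on $S$.

\subsection{Thin Pieces}
When $v(X)$ is small, a minimizer can only cross $U$ in narrow strips.

\begin{prop}
\label{neck}
For every $\delta>0$ there is $v_0=v_0(\Lambda,\delta)>0$ with the following property. Suppose that $v(X)<v_0$, that $S$ is a minimizer in a finite cover of $X$, and that $x\in S_U$. Then there are $\rho(x)\in(0,\delta)$ and an embedding
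\[
\Phi_x\colon[-50,50]\times[0,1]\to S
\]
such that the two long sides map into $\bd S$, the arc $\Phi_x(\{0\}\times[0,1])$ contains $x$, and the pulled back metric multiplied by $\rho(x)^{-2}$ is $\delta$-close to the Euclidean metric in $C^2$.
\end{prop}

\begin{proof}
Suppose not, and take counterexamples $Z_k,F_k,X_k,X_k',S_k,x_k$ with $v(X_k)\to0$. Let $y_k\in X_k$ be the image of $x_k$. We pass to subsequences freely.

{\bf Step 1.} We show that $X_k$ looks like a slab near $y_k$. By Schoen's estimate \cite{schoen}, the second fundamental form of $F_k$ and all its derivatives are uniformly bounded within distance $\frac12$ of $y_k$. Since $v(X_k)\to0$, geodesic balls near $y_k$ which lie in $\inter X_k$ have radii tending to zero. In particular, a nearest point $p_k\in\bd X_k$ to $y_k$ exists, and its distance from $y_k$ tends to zero.

Let $B_k$ be the largest open ball in $\inter X_k$ tangent to $\bd X_k$ at $p_k$. Its closure contains $y_k$, and its diameter $\rho_k$ tends to zero. Rescale by $\rho_k^{-1}$. Then $Z_k$ converges smoothly to $\R^3$ and $B_k$ converges to a ball $B$ of diameter one. On each bounded set, $F_k$ consists of disjoint sheets whose curvature tends to zero.

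The sheet through $p_k$ touches $\bd B_k$ only at $p_k$, and it is strictly less curved than $\bd B_k$. By maximality, a second sheet touches $\bd B_k$. The two sheets converge to planes tangent to $B$. These planes do not cross, because the sheets are disjoint. They are also distinct, because two disjoint graphs lying on the same side of a ball cannot both touch it. So we may take them to be $\{z=0\}$ and $\{z=1\}$. Any further sheet between these two would be a graph separating them, and so would meet $B_k$. Thus the region between them belongs to $X_k$, and the rescaled manifolds $(X_k,y_k)$ converge smoothly to the slab $\R^2\times[0,1]$. The slab is simply connected, so the same holds for $(X_k',x_k)$.

{\bf Step 2.} By Proposition \ref{relative}, the rescaled surfaces $(S_k,x_k)$ have locally bounded curvature. They converge smoothly, as pointed immersions, to a complete, two-sided, stable minimal surface in the slab, which meets the boundary orthogonally along its own boundary. Repeated reflection gives a complete stable minimal surface in $\R^3$, and this must be a plane \cite{fcs}. Hence the limit is a horizontal plane or a vertical strip.

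In the first case, $S_k$ contains a nearly flat horizontal disk of radius $3$. Replace it by the cylinder joining its boundary to the bottom of the slab. This preserves the relative homology class. It removes area $9\pi-o(1)$ and adds area at most $6\pi+o(1)$, contradicting minimality. So the limit is a vertical strip of width one. Then $\Phi_{x_k}$ exists for large $k$ with $\rho(x_k)=\rho_k$, which is a contradiction.
\end{proof}

The strips may be arbitrarily numerous, so their total area is not controlled. For this reason we apply \eqref{free-stability} separately to each part of $S$ between them.

\begin{prop}
\label{gap}
There is $v_0=v_0(\Lambda)>0$ such that, if $v(X)<v_0$, then every minimizer in every finite cover of $X$ is a sphere, a disk, or an annulus.
\end{prop}

\begin{proof}
Take $v_0$ from Proposition \ref{neck}, for a small $\delta$ chosen below. Let $S$ be a minimizer. If $S_U$ is empty, then \eqref{free-stability} with $f=1$ gives $\chi(S)>0$. So assume that $S_U$ is not empty. Then $\bd S$ is not empty either, and it suffices to show that $\chi(S)\ge0$. For $x\in S_U$, write
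\[
N(x)=\Phi_x([-10,10]\times[0,1]),\qquad N^+(x)=\Phi_x([-50,50]\times[0,1]).
\]

{\bf Step 1.} We claim that if $N(x)$ meets $N(y)$, then $\rho(y)\le2\rho(x)$ and $y\in N^+(x)$. Suppose that $\rho(y)>2\rho(x)$. Start at a common point and move toward the middle line of $N(y)$. Within distance $1.1\rho(x)$ we reach a point at distance at least $0.9\rho(x)$ from $\bd S$. This point lies in $N^+(x)$. But every point of $N^+(x)$ is within $0.6\rho(x)$ of $\bd S$, a contradiction. Thus $\rho(y)\le2\rho(x)$. Now $y$ is within $11\rho(y)\le22\rho(x)$ of $N(x)$, so $y\in N^+(x)$.

{\bf Step 2.} By Step 1 and compactness, $\rho$ is bounded below on $S_U$. So there is a finite maximal family of disjoint sets $N(x_1),\dots,N(x_m)$. Cut $S$ along the $m$ arcs $\Phi_{x_i}(\{0\}\times[0,1])$. Let $Q$ be a component of the result, and let $k\ge1$ be the number of halves of the sets $N(x_i)$ that it contains.

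Consider $y\in Q\cap S_U$. By maximality, $N(y)$ meets some $N(x_i)$. Follow a path in $N(y)$ from $y$ until it first meets one of these sets, say $N(x_j)$. Then a half of $N(x_j)$ lies in $Q$, and $y\in N^+(x_j)$ by Step 1. Therefore
\begin{equation}
\label{bad-area}
\vert Q\cap S_U\vert\le200\,\delta^2k.
\end{equation}

{\bf Step 3.} Let $s$ be the first coordinate of the maps $\Phi_{x_i}$. Define $f=\vert s\vert/10$ on the $k$ halves in $Q$, let $f=1$ on the rest of $Q$, and let $f=0$ outside $Q$. Below, $C$ depends only on $\Lambda$. We have
\[
\int_S\vert\grad f\vert^2\le\left(\tfrac1{10}+C\delta\right)k,\qquad\int_SRf^2\ge-C\delta^2k,
\]
where the second inequality uses \eqref{bad-area}. The surface $Q$ has $2k$ corners, each with angle within $C\delta$ of $\pi/2$. On each of the $k$ halves, the integral of $\vert K_S\vert$ and the total absolute geodesic curvature of the sides are at most $C\delta$. The Gauss-Bonnet theorem for $Q$ thus gives
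\[
\int_SK_Sf^2+\int_{\bd S}\kappa f^2\le2\pi\chi(Q)-\pi k+C\delta k.
\]
Substituting in \eqref{free-stability} and choosing $\delta$ small, we get $2\pi\chi(Q)\ge(\pi-\frac15)k$. Since $\chi(Q)\le1$, this forces $\chi(Q)=1$ and $k\le2$. In particular $\chi(Q)\ge k/2$. The numbers $k$ add up to $2m$, so
\[
\chi(S)=\sum_Q\chi(Q)-m\ge0. \qedhere
\]
\end{proof}

\begin{corollary}
\label{large}
A piece $X$ satisfies $v(X)\ge v_0$ in each of the following cases.
\begin{itemize}
\item[(a)] $\widehat X$ is closed and aspherical.
\item[(b)] $\widehat X$ is Seifert fibered with non-empty incompressible boundary, and is not an $I$-bundle.
\end{itemize}
\end{corollary}

\begin{proof}
Suppose that $v(X)<v_0$. Let $N$ be a finite cover of $\widehat X$, and let $X'\subset N$ be the preimage of $X$. By excision, $H_2(X',\bd X')\cong H_2(N,\bd N)$. Apply Proposition \ref{gap}, and fill in those boundary circles which lie on the capping balls. We find that $H_2(N,\bd N)$ is generated by maps of spheres, disks, and annuli, with boundaries mapped to $\bd N$.

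In case (a), choose $N$ with $b_1(N)>0$, using Proposition \ref{geometrization}. Then $H_2(N)$ is non-zero and generated by spheres, which contradicts $\pi_2(N)=0$. In case (b), choose $N=B\times S^1$ with $B$ orientable and $\chi(B)<0$. One of the generators must project to $(B,\bd B)$ with non-zero degree. The image of its fundamental group then has finite index in the non-abelian free group $\pi_1(B)$. This is impossible, since that image is cyclic.
\end{proof}

\subsection{The Count}
It remains to realize the prime and torus decompositions by stable families.

\begin{proof}[Proof of Theorem \ref{theorem-count}]
Starting from $Z$, apply Proposition \ref{msy}(a) to any piece $X$ with $\widehat X$ reducible, and cut along the resulting surface. By the Kneser-Milnor theorem the process stops, and the aspherical manifolds among the final $\widehat X$ are exactly the aspherical prime summands of $Z$. Corollary \ref{large}(a) gives
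\[
a(Z)\le\vol(U_1)/v_0.
\]

Now choose a system $\mathcal T$ of $\tau(Z)$ disjoint, pairwise non-parallel, incompressible tori in these summands. Call the components obtained by cutting along $\mathcal T$ \emph{blocks}, ignoring any summand which contains no torus of $\mathcal T$. By maximality, every incompressible torus in a block is boundary parallel. So each block is hyperbolic or Seifert fibered, and a Seifert block has at most three boundary tori (Proposition \ref{geometrization}).

Apply Proposition \ref{msy}(b) to the tori of $\mathcal T$ one at a time. At each stage, cut along the resulting minimal surface, and carry the remaining tori along by the ambient isotopy of the capped piece. They stay incompressible and are not boundary parallel. If the minimal surface is a Klein bottle, its tubular neighborhood corresponds to a block which is a twisted $I$-bundle, and this block disappears. We end with a stable family in which every block other than an $I$-bundle occurs as $\widehat X$ for its own piece $X$. By Corollary \ref{large}(b), at most $\vol(U_1)/v_0$ Seifert blocks are not $I$-bundles.

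By Proposition \ref{volume}, the total number of boundary tori of the hyperbolic blocks is at most
\[
6^{-3/2}\int_U\vert R\vert^{3/2}\,dv\le C(\Lambda)\vol(U_1).
\]
Finally, suppose that a torus of $\mathcal T$ has $I$-bundles on both sides. A twisted $I$-bundle has connected boundary, and the two ends of a product block come from the same member of $\mathcal T$. So this torus is the only member of $\mathcal T$ in its summand. Altogether,
\[
\tau(Z)\le a(Z)+3\vol(U_1)/v_0+C(\Lambda)\vol(U_1). \qedhere
\]
\end{proof}

\section{Decomposing the Manifold}
\label{section-decomposition}

Theorem \ref{theorem-main} is trivial for closed manifolds. Until Section \ref{subsection-converse}, we assume that $M$ is non-compact and satisfies (ii).

\subsection{Finiteness}
An embedded torus in a three-manifold $W$ is \emph{injective} if its fundamental group injects into that of $W$. Two injective tori are \emph{equivalent} in $W$ if they lie in the same component and determine conjugate subgroups. An equivalence in $W$ always holds in some compact submanifold of $W$.

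\begin{prop}
\label{finite}
There is a bound on the number of disjoint, pairwise inequivalent, injective tori in $M$. There is also a bound on the number of disjoint compact submanifolds $X\subset M$ with $\widehat X$ closed and aspherical. Moreover, for every domain $K$, there is a bound on the number of disjoint, pairwise inequivalent, injective tori in each non-compact component $E$ of $M-\inter K$.
\end{prop}

\begin{proof}
Any finite family of either kind lies in a domain $\Omega$ from Proposition \ref{closing}. Let $Z$ be its double. Theorem \ref{theorem-count} bounds $a(Z)+\tau(Z)$ independently of $\Omega$. The manifolds $\widehat X$ are distinct prime summands of $Z$, so there are at most $a(Z)$ of them.

Since $Z$ retracts onto $\Omega\subset M$, the tori remain injective and inequivalent in $Z$. Make them transverse to a system of spheres giving the prime decomposition. An intersection circle which is innermost on a sphere is inessential on its torus. Surger that torus along the innermost disk and discard the resulting sphere. This keeps the tori disjoint and does not change their subgroups. After finitely many steps the tori lie in the prime summands, where they are incompressible and pairwise non-parallel. So there are at most $\tau(Z)$ of them.

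For the last statement, smooth the doubled metric on the double of $E$ near $\bd E$. This manifold satisfies (ii) and retracts onto $E$, so the first statement applies to it.
\end{proof}

\subsection{Admissible Domains}
We next improve the exhaustion from Proposition \ref{exhaustion}.

\begin{defn}
An injective torus $T\subset W$ is \emph{peripheral} in $W$ if, outside every compact subset of $W$, there is an injective torus equivalent to $T$ in $W$. A domain $\Omega\subset M$ is \emph{admissible} if $\bd\Omega$ consists of spheres and tori, and each of the tori is injective and peripheral in $M-\inter\Omega$.
\end{defn}

\begin{prop}
\label{admissible}
Every domain $K$ lies in the interior of an admissible domain.
\end{prop}

\begin{proof}
Let $E=M-\inter K$. Call a domain \emph{good} if it contains $K$ in its interior and its boundary consists of spheres and of tori which are injective and peripheral in $E$.

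{\bf Step 1.} Good domains exist. Take an exhaustion $\Omega_j$ from Proposition \ref{exhaustion} with $\Omega_j\subset\inter\Omega_{j+1}$. By Proposition \ref{finite}, the tori in $\bigcup_j\bd\Omega_j$ which are injective in $E$ fall into finitely many equivalence classes. For large $j$, every class that occurs in $\bd\Omega_j$ occurs infinitely often. So every torus of $\bd\Omega_j$ which is injective in $E$ is peripheral in $E$.

Suppose that some torus of $\bd\Omega_j$ is not injective in $E$. By van Kampen's theorem and the loop theorem, some torus of $\bd\Omega_j$ has a compressing disk in $\inter E$ whose interior misses $\bd\Omega_j$. Add a neighborhood of this disk to $\Omega_j$, or remove one, according to the side on which it lies. This replaces that torus by a sphere and leaves the other boundary components unchanged. Repeating the process gives a good domain.

{\bf Step 2.} Let $\Omega$ be a good domain with the fewest boundary tori. We show that it is admissible. Let $T\subset\bd\Omega$ be a torus, and let $T'$ be a torus equivalent to $T$ in $E$ which lies outside $\Omega$ and outside a given compact set. Choose a compact submanifold $W\subset E$, containing $\bd\Omega\cup T'$ in its interior, in which $T$ and $T'$ are equivalent. By Proposition \ref{spheres}, $W$ has a reducing system which contains the spheres of $\bd\Omega$ and misses $T'$ and the tori of $\bd\Omega$. In one of its capped pieces, $T$ and $T'$ cobound a product, and any tori of $\bd\Omega$ inside this product are levels.

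Let $T_1$ be the first torus of $\bd\Omega\cup T'$ after $T$ in the product. Remove slightly enlarged capping balls from the product between $T$ and $T_1$. This gives a domain $P\subset\inter E$, bounded by $T$, $T_1$, and spheres, with $P\cap\bd\Omega\subset T\cup T_1$. If $T_1\subset\bd\Omega$, then adding $P$ to $\Omega$ or removing it, and taking the component containing $K$, gives a good domain with fewer tori. Hence $T_1=T'$. Then $P\subset M-\inter\Omega$, so $T$ and $T'$ are equivalent in $M-\inter\Omega$.
\end{proof}

Between two admissible domains, each inner torus simply continues outward.

\begin{prop}
\label{product}
Let $\Omega\subset\inter\Omega'$ be admissible domains, and let $\mathcal S$ be a reducing system for $W=\Omega'-\inter\Omega$. If a capped piece $N$ of $W\vert\mathcal S$ contains a torus $T\subset\bd\Omega$, then $N\cong T^2\times I$ and its other boundary torus belongs to $\bd\Omega'$.
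\end{prop}

\begin{proof}
Put $O=M-\inter\Omega$ and $O'=M-\inter\Omega'$. Choose a torus $T^*\subset\inter O'$ equivalent to $T$ in $O$. Choose a compact submanifold $C\subset O'$, containing $T^*$ and a collar of $\bd\Omega'$, such that $T$ and $T^*$ are equivalent in $W\cup C$. Let $T_1',\dots,T_n'$ be the tori of $\bd\Omega'$. They are peripheral in $O'$, so there are disjoint tori $T_i''\subset O'-C$ with $T_i''$ equivalent to $T_i'$ in $O'$. Let $C'\subset O'$ be a compact submanifold containing $C$ and neighborhoods of the $T_i''$, in which all these equivalences hold.

By Proposition \ref{spheres}, $C'$ has a reducing system $\mathcal S'$ which misses $T^*$ and all the $T_i'$ and $T_i''$. Remove thin open neighborhoods of the $T_i''$ from $C'$ to obtain $C''\supset C$. Then $\mathcal S'$ is a reducing system for $C''$. By Proposition \ref{spheres}(b) and (c), the capped piece of $C''\vert\mathcal S'$ containing $T_i'$ is a product whose other end is not in $\bd\Omega'$. We call these products collars.

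Now cut $W\cup C''$ along $\mathcal S$, $\mathcal S'$, and the spheres of $\bd\Omega'$. Each capped piece is either a capped piece of $W\vert\mathcal S$ with collars attached, or a capped piece of $C''\vert\mathcal S'$. So all of them are irreducible. The tori $T$ and $T^*$ are equivalent in $W\cup C''$. By Proposition \ref{spheres}(b), they cobound a product in the piece $N^+$ obtained by attaching collars to $N$. Since $T^*\subset\inter O'$, it lies in one of the collars, and it is a level there. Thus $N^+$ is a product running from $T$ to the free end of that collar. The same follows for $N$.
\end{proof}

We can now prove the main implication.

\begin{proof}[Proof that \emph{(ii)} implies \emph{(iii)}]
By Proposition \ref{admissible}, $M$ has an exhaustion by admissible domains with $\Omega_j\subset\inter\Omega_{j+1}$. Let $W_0=\Omega_1$ and $W_j=\Omega_{j+1}-\inter\Omega_j$. Choose a reducing system in each $W_j$. Together with the spheres in the boundaries $\bd\Omega_j$, these form a locally finite family. Cut $M$ along this family, cap with balls, and let $P$ be a component of the result.

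The manifold $P$ is a union of capped pieces of the $W_j$, glued along tori. Let $N$ be one of these pieces with $j$ as small as possible. Then $\bd N$ consists of tori of $\bd\Omega_{j+1}$. By Proposition \ref{product}, an infinite chain of products is attached to each of them. Hence
\[
P=N\cup(\bd N\times[0,\infty))\cong\inter N,
\]
and $P$ is toral.

Recall that $N$ is irreducible. If it is closed, then it is spherical or aspherical. If it has boundary and is not a solid torus, then its boundary tori are injective in $N$, and hence in $M$. Tori arising in this way from different summands are inequivalent, because they lie in different free factors of $\pi_1(M)$. By Proposition \ref{finite}, only finitely many summands are closed and aspherical or have an injective boundary torus. All the others are spherical space forms or copies of $\R^2\times S^1$.
\end{proof}

\subsection{The Converse and the Corollaries}
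\label{subsection-converse}
It is clear that (i) implies (ii), so the following completes the proof of Theorem \ref{theorem-main}.

\begin{proof}[Proof that \emph{(iii)} implies \emph{(i)}]
Give each spherical summand a round metric, and give $\R^2\times S^1$ the product metric of a paraboloid and a circle. On each of the finitely many other summands, choose a metric which equals $dt^2+t\,g_{\text{flat}}$ on every end $T^2\times[1,\infty)$. This model has $R=\frac1{2t^2}$. All of these metrics are complete, and $R>0$ outside a compact subset of the disjoint union of the summands.

The capping balls form a locally finite family, and we may shrink them to geodesic balls with summable radii. Only finitely many pairs of balls meet $\{R\le0\}$, and we glue these arbitrarily. For every other pair, use the Gromov-Lawson connected sum construction \cite{gl-sum} inside the balls, with a neck of length at least one. This gives a metric on $M$ with $R>0$ outside a compact set. A divergent path either crosses infinitely many necks, or eventually diverges in one summand together with its adjacent necks. In the second case its length is infinite because the summand is complete and the radii are summable. So the metric is complete.
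\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-irreducible}]
We may assume that $M$ is non-compact. Each sphere of the decomposition in (iii) bounds a unique ball, and any two of these balls are nested or disjoint. If there is an infinite increasing chain of them, its union is open and closed by local finiteness. Then $M$ is exhausted by balls, so $M\cong\R^3$. Otherwise, capping the complement of the maximal balls recovers $M$. So $M$ is itself a summand, and is toral.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-index}]
The hypersurface is stable outside a compact set. Let $\overline R$ be the ambient scalar curvature and $A$ the second fundamental form. The Gauss equation turns the stability inequality into
\[
\int_M2\vert\grad f\vert^2+Rf^2\ge\int_M(\overline R+\vert A\vert^2)f^2\ge0.
\]
Thus (ii) holds with $\gamma=2$.
\end{proof}

\appendix

\section{Quoted Results}
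\label{appendix}

We collect here the results on three-manifolds and minimal surfaces used above. A \emph{reducing system} for a compact three-manifold $W$, possibly disconnected, is a finite family $\mathcal S$ of disjoint spheres in $\inter W$ such that $\widehat X$ is irreducible for every component $X$ of $W\vert\mathcal S$. We call these manifolds $\widehat X$ the \emph{capped pieces}.

\begin{prop}
\label{spheres}
Let $W$ be a compact three-manifold.
\begin{itemize}
\item[(a)] Given finitely many disjoint spheres and injective tori in $W$, there is a reducing system which contains the interior spheres and misses the tori. It remains reducing after cutting along any of the tori.
\item[(b)] Two disjoint, equivalent, injective tori which miss a reducing system lie in the same capped piece and cobound a product there.
\item[(c)] An injective torus in the interior of $T^2\times I$ cuts it into two products; we call such a torus a level. An injective torus in the twisted $I$-bundle over the Klein bottle is boundary parallel.
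\end{itemize}
\end{prop}

For (a), apply Kneser's theorem after cutting along the given surfaces, and recall that cutting and gluing along incompressible surfaces preserve irreducibility \cite{hempel}. For (b), the groups of the capped pieces are free factors, so the tori lie in one capped piece and are equivalent in it. That piece is aspherical, so they are homotopic, and \cite[Proposition 5.4]{waldhausen} applies. Part (c) is the classification of incompressible surfaces in $I$-bundles.

The next statements are consequences of geometrization and, for (a), of Agol's theorem \cite{agol}. See \cite{afw} for an account.

\begin{prop}
\label{geometrization}
\begin{itemize}
\item[(a)] A closed irreducible three-manifold is spherical or aspherical. In the second case it has a finite cover with positive first Betti number.
\item[(b)] Let $N$ be compact and irreducible, with non-empty incompressible toral boundary. If every embedded incompressible torus in $N$ is boundary parallel, then either $\inter N$ is hyperbolic with finite volume, or $N$ is Seifert fibered with at most three boundary components.
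\item[(c)] A compact Seifert manifold with non-empty incompressible boundary is an $I$-bundle over the torus or the Klein bottle, or else is finitely covered by $B\times S^1$ with $B$ orientable and $\chi(B)<0$.
\end{itemize}
\end{prop}

\begin{prop}
\label{volume}
Let $Z$ be a closed Riemannian three-manifold, and let $V(Z)$ be the total volume of the hyperbolic pieces in its geometric decomposition. Then
\[
\int_{\{R\le0\}}\vert R\vert^{3/2}\,dv\ge6^{3/2}\,V(Z).
\]
The total number of cusps of these pieces is at most $V(Z)$.
\end{prop}

If $V(Z)>0$, Perelman's work shows that the Yamabe invariant of $Z$ is $-6V(Z)^{2/3}$; see \cite[Section 8]{perelman}, \cite[Section 93]{kl}, and \cite{anderson}. The inequality follows by applying H\"older's inequality to the Yamabe quotient. The bound on cusps follows from a theorem of Adams \cite{adams}.

\begin{prop}
\label{msy}
Let $X$ be a compact Riemannian three-manifold whose boundary is minimal or empty.
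\begin{itemize}
\item[(a)] If $\widehat X$ is reducible, then $\inter X$ contains an embedded minimal surface which is a projective plane or a sphere that is essential in $\widehat X$.
\item[(b)] Suppose that $\widehat X$ is irreducible and that $T\subset\widehat X$ is an incompressible torus which is not boundary parallel. Then $\inter X$ contains an embedded minimal torus isotopic to $T$ in $\widehat X$, or an embedded minimal Klein bottle whose tubular neighborhood has boundary isotopic to $T$ in $\widehat X$.
\end{itemize}
In each case the two-sided cover of the minimal surface is stable.
\end{prop}

This comes from minimizing area in the isotopy class in $X$ of an essential sphere or of $T$, following Meeks-Simon-Yau \cite[Theorem 1, Remark 3.27, and Section 6]{msy}. After surgery along disks, a minimizing sequence is isotopic to parallel copies of the limit surfaces, or of the boundaries of their tubular neighborhoods, together with components contained in balls. The surgeries retain an essential sphere in case (a), and a torus isotopic to $T$ in $\widehat X$ in case (b). The corresponding limit surface is therefore not a component of $\bd X$. If its two-sided cover were unstable, pushing off along the first eigenfunction and undoing the surgeries with thin tubes would give area below the infimum.

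\begin{prop}
\label{relative}
Let $X$ be a compact oriented Riemannian three-manifold. Every class in $H_2(X,\bd X;\Z)$ has an area minimizing representative. Its support is a disjoint union of smooth, compact, embedded, two-sided, stable minimal surfaces, which meet $\bd X$ exactly along their boundaries and do so orthogonally. Their curvature at a point is bounded in terms of the geometry of $X$ and $\bd X$ near that point.
\end{prop}

Existence and interior regularity are classical, and boundary regularity is due to Gr\"uter \cite{gruter}. The curvature estimate is that of \cite{schoen} in the interior and of \cite{glz} at the boundary. Its proof is local: if it failed, point selection and reflection would give a complete, non-flat, two-sided stable minimal surface in $\R^3$, contrary to \cite{fcs}.

\end{document}
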